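\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\tubes}{\mathbb{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\err}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}

\title{Improved Kakeya-type estimates in $\RR^4$\\ under the polynomial Wolff axioms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guth and Zahl conjectured that $\delta$-tubes obeying the polynomial Wolff axioms satisfy the Kakeya maximal estimate. In $\RR^4$ they proved such an estimate at dimension $3+1/40$. We raise this to $3+1/7$. We also show that the union of $\delta^{-3}$ such tubes has volume at least $\delta^{3/4+\eps}$, which corresponds to dimension $3+1/4$. Guth and Zahl reached this exponent under a trilinearity hypothesis, which we remove. We make no assumption on the directions of the tubes. The conjecture itself remains open.
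\end{abstract}

\section{Introduction}

A compact subset of $\RR^n$ is called a Kakeya set if it contains a unit segment in each direction. The Kakeya conjecture predicts that such sets have dimension $n$. Davies \cite{D} proved this for $n=2$, and Wang and Zahl \cite{WZ} proved it for $n=3$.

In its discretized form, the problem asks how heavily a family of thin tubes can overlap. The classical hypothesis is that the tubes have separated directions. Wolff \cite{W} noticed that his argument only needs the tubes not to cluster near planes. In $\RR^4$ tubes can also cluster near a quadric, and this led Guth and Zahl \cite{GZ} to the following condition.

By a \emph{$\delta$-tube} we mean the $\delta$-neighborhood of a unit segment, contained in $B(0,2)$. A \emph{shading} of a tube $T$ is a measurable set $Y(T)\subset T$. The \emph{complexity} of a semi-algebraic set is the least total degree of a list of polynomials describing it. We write $A\lessapprox B$ if $A\leq C_\eps\delta^{-\eps}B$ for every $\eps>0$.

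\begin{defn}
A family $\tubes$ of $\delta$-tubes in $\RR^n$ satisfies the \emph{polynomial Wolff axioms}, with constants $K_1\le K_2\le\cdots$, if
\begin{equation}\label{PWA}
\big|\{T\in\tubes\colon |T\cap S|\geq\lambda|T|\}\big|\leq K_N|S|\,\delta^{1-n}\lambda^{-n}
\end{equation}
for all $\delta\le\lambda\le1$ and all semi-algebraic $S$ of complexity at most $N$.\footnote{Only basic semi-algebraic sets appear in \cite{GZ}. Allowing finite unions changes nothing but the constants.}
\end{defn}

\begin{conj}[\cite{GZ}]\label{conj}
Such families satisfy $\big\Vert\sum_{T}\chi_T\big\Vert_{n/(n-1)}\lessapprox1$.
\end{conj}

For $n=4$, Guth and Zahl proved a maximal estimate at dimension $3+1/40$. They obtained dimension $3+1/4$ when typical triples of intersecting tubes are quantitatively independent.

Tubes with separated directions satisfy \eqref{PWA} up to a factor $\delta^{-\eps}$ \cite{Z,KR}, and later work has concentrated on that case. Katz and Zahl \cite{KZ} introduced the planebrush and reached $3.049$ for the maximal function and $3.059$ for Hausdorff dimension. The first number was raised to $3.054$ in \cite{B+}. The second was raised to $3.065$ by Moreira \cite{M} and to $3.073$ by Rai Choudhuri \cite{RC2}. For sticky families, Rai Choudhuri \cite{RC1} obtained $13/4$, and Wang and Zakharov \cite{WZak} obtained full dimension.

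In 2026 OpenAI released a proof that Kakeya sets in $\RR^4$ have dimension four \cite{O1}. It then announced the local smoothing conjecture in all dimensions (see \cite{XW}), which implies the maximal conjecture for separated directions. We use neither result. A family satisfying \eqref{PWA} need not have separated directions, and as far as we know these results give neither Conjecture \ref{conj} nor the theorems below. We return to this point in Section \ref{last}.

\subsection{A maximal function estimate in $\RR^4$}

\begin{theorem}\label{maxThm}
If $\tubes$ is a family of $\delta$-tubes in $\RR^4$ satisfying the polynomial Wolff axioms, then
\[
\Big\Vert\sum_{T\in\tubes}\chi_T\Big\Vert_{d/(d-1)}\lessapprox\delta^{1-4/d},\qquad d=3+\frac17 .
\]
\end{theorem}

Proposition \ref{quantProp} records how the constant depends on the $K_N$. The only Kakeya estimates used in the proof are those of Wolff.

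\subsection{A volume estimate in $\RR^4$}

For dense shadings we can use the theorem of Wang and Zahl, and the exponent improves.

\begin{theorem}\label{volThm}
For each $\eps>0$ there are $c,\eta>0$ and $N$ with the following property. If $\tubes$ is a family of $\delta$-tubes in $\RR^4$ satisfying the polynomial Wolff axioms, and $|Y(T)|\geq\delta^\eta|T|$ for all $T\in\tubes$, then
\[
\Big|\bigcup_{T\in\tubes}Y(T)\Big|\geq cK_N^{-1}\delta^{3/4+\eps}\big(\delta^3|\tubes|\big).
\]
\end{theorem}

The arguments in \cite{GZ,KZ,RC2} lose most when the tubes through a point lie near a 2-plane, but not within $\delta$ of it. The trilinear estimate then carries a power of the angle. We avoid this loss by choosing a scale $\rho$ and treating the scales above and below it differently.

Above $\rho$, the directions through a point branch only along one plane, and a version of the planebrush of \cite{KZ} applies. At scale $\rho$ they leave the plane. Two tubes inside a $\rho$-tube, together with a third that merely crosses it, then form a trilinear triple after rescaling, with no loss in the angle. We apply the grains decomposition of \cite{GZ} in these rescaled coordinates, and a three-dimensional Kakeya estimate inside each grain. The last step follows Rai Choudhuri \cite{RC2}, who applied \cite{WZ} inside a grain. We use entropy to add up the contributions of the two ranges of scales.

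\section{Preliminaries}

\subsection{Known estimates}

A shading satisfies the \emph{two-ends condition} with exponent $\eps_0$ and error $\alpha$ if $|Y(T)\cap B(x,r)|\le\alpha r^{\eps_0}|Y(T)|$ for all balls whose radius lies between the thickness of $T$ and $1$.

\begin{theorem}\label{known}
Let $\nu$ be a finite measure on $\sigma$-tubes in $\RR^n$ such that $\nu\{T\subset B\}\leq A|B|$ for every rectangular prism $B$. Suppose that $|Y(T)|\geq\lambda|T|$ and $Y(T)\subset U$ for all $T$. Then for each $\eta>0$:
\begin{itemize}
\item[(a)] If $n=3$, then $|U|\gtrsim_\eta\sigma^{1/2+\eta}\lambda^{5/2}\Vert\nu\Vert/A$.
\item[(b)] If $n=3$, then $|U|\gtrsim_\eta\sigma^{\eta}\lambda^{C_\eta}\Vert\nu\Vert/A$.
\item[(c)] If $n=4$ and the shadings are two-ends with exponent $\eps_0$ and error $\alpha\geq1$, then $|U|\gtrsim_{\eta,\eps_0}\alpha^{-C_{\eta,\eps_0}}\sigma^{1+\eta}\lambda^2\Vert\nu\Vert/A$.
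\end{itemize}
\end{theorem}

Parts (a) and (c) are Wolff's hairbrush estimates \cite{W}; for the two-ends form see \cite{KZ} and \cite[Theorem 4.2]{GZ}. Part (b) is \cite[Theorem 1.2]{WZ}. These results are usually stated for counting measure with $A\sim\sigma^{1-n}$. To obtain the weighted form, sample tubes at random with intensity $\sigma^{\eta}\nu/(A\sigma^{n-1})$, and apply Chernoff's inequality to a polynomial-size net of prisms. If the expected number of sampled tubes is bounded, a single tube already gives the estimate.

We also use Wongkew's theorem \cite{Won}: if $Z\subset\RR^4$ is an algebraic hypersurface of bounded degree and $r\geq\sigma$, then $|N_\sigma(Z)\cap B(x,r)|\lesssim\sigma r^3$.

\subsection{Configurations and entropy}

In what follows $\delta$ runs through a sequence tending to $0$, and $A\lessapprox B$ means $A\le\delta^{-o(1)}B$. We pass to subsequences freely, so that all exponents converge. An event is \emph{negligible} if its probability is at most $\delta^c$ for a fixed $c>0$, and \emph{substantial} if its probability is $\delta^{o(1)}$. Along a subsequence, every event is one or the other.

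Points of $\RR^4$ are written $(t,y)$, and $t$ is called time. A line $L$ has coefficients $(a,v)\in\RR^6$. We put $L(t)=(t,a+tv)$ and $\xi=(1,v)$.

\begin{defn}
A \emph{configuration} with parameters $\Gamma\geq1$, $\lambda\in[\delta,1]$ and fixed $\eps_0>0$ is a random pair $(L,t)$, with $t\in[0,1]$, that has the following properties.
\begin{itemize}
\item[(C1)] For each fixed $N$ we have $\Pr(L(I)\subset S)\lessapprox\Gamma|I|^{-4}(|S|+\delta^N)$, uniformly over intervals $I\subset[0,1]$ and semi-algebraic sets $S$ of complexity at most $N$.
\item[(C2)] The vector $(a,v)$ is bounded and has density at most $\delta^{-O(1)}$.
\item[(C3)] $\Pr(t\in B\mid L)\lessapprox|B|/\lambda$ for measurable $B$, and $\Pr(t\in I\mid L)\lessapprox|I|^{\eps_0}$ for intervals of length at least $\delta$.
\end{itemize}
\end{defn}

Let $X_r$ be the grid $r$-cube containing $L(t)$, and put $X=X_\delta$. Let $t_r$ be the grid $r$-interval containing $t$, and let $R_r$ be the grid $r$-cube containing $(a,v)$. For $r=1$ we take these variables to be constant. Let $E$ be the union of the possible values of $X$.

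Given a substantial event $\mathcal A$, we may discard the lines with $\Pr(\mathcal A\mid L)<\Pr(\mathcal A)/2$ and condition on what remains of $\mathcal A$. This gives a configuration with the same parameters and a smaller set $E$. We call it a \emph{refinement}.

If $\zeta$ takes $\delta^{-O(1)}$ values, $H(\zeta\mid\zeta')$ denotes the limit of the conditional Shannon entropy divided by $\log(1/\delta)$. Mutual information $I(\zeta;\zeta')$ is normalized in the same way. We use three standard facts.
\begin{itemize}
\item If $\zeta'$ determines $\zeta$ up to $\delta^{-s}$ choices outside a negligible event, then $H(\zeta\mid\zeta')\le s$.
\item If $\Pr(\zeta=z\mid\zeta')\lessapprox\delta^s$ for all $z$, then $H(\zeta\mid\zeta')\geq s$. This bound persists in every refinement, because the relative entropy of the refined law is $o(\log(1/\delta))$.
\item Call $\zeta$ \emph{uniform} if it takes $\lessapprox\delta^{-H(\zeta)}$ values, each with probability $\lessapprox\delta^{H(\zeta)}$. By dyadic pigeonholing, any finite list of variables is uniform in some refinement. With probability $1-o(1)$, a uniform variable takes a value whose probability is $\delta^{H(\zeta)+o(1)}$.
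\end{itemize}

Both theorems will follow from the next statement.

\begin{prop}\label{mainProp}
Every configuration satisfies $\Gamma|E|\gtrapprox\lambda^{22/7}\delta^{6/7}$. If $\lambda=1$, then $\Gamma|E|\gtrapprox\delta^{3/4}$.
\end{prop}

\subsection{The two-ends reduction}

We begin with a quantitative form of Theorem \ref{maxThm}.

\begin{prop}\label{quantProp}
For each $\eps>0$ there are $c>0$ and $N$ such that the following is true. If $\tubes$ satisfies the polynomial Wolff axioms in $\RR^4$ and $|Y(T)|\geq\lambda|T|$ for all $T$, then
\[
\Big|\bigcup_{T\in\tubes}Y(T)\Big|\geq cK_N^{-1}\lambda^{22/7}\delta^{6/7+\eps}\big(\delta^3|\tubes|\big).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{maxThm} using Proposition \ref{quantProp}]
Let $U=\{\sum\chi_T\sim\mu\}$, with $\mu\geq1$ dyadic. Pigeonholing gives $\lambda$ and $\tubes'\subset\tubes$ such that $|T\cap U|\sim\lambda|T|$ on $\tubes'$ and $\mu|U|\lessapprox\lambda\delta^3|\tubes'|$. The proposition gives $\mu\lessapprox\lambda^{1-d}\delta^{d-4}$. Since $\delta^3|\tubes|\lesssim1$, we obtain $\mu^{d/(d-1)}|U|\lessapprox\delta^{(d-4)/(d-1)}$. Now sum over $\mu$.
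\end{proof}

\begin{proof}[Proof of Proposition \ref{quantProp} and Theorem \ref{volThm} using Proposition \ref{mainProp}]
Write $K=K_N$. Taking $S=B(0,2)$ in \eqref{PWA} gives $\delta^3|\tubes|\lesssim K$. Hence \eqref{PWA} also holds for $\lambda<\delta$, up to a constant. For the same reason, a single tube proves Proposition \ref{quantProp} when $\lambda\le\delta$.

Next, pigeonhole the density $u$ of $\bigcup Y(T)$ in $\delta$-cubes, and replace the shadings by the cubes of density $\sim u$ that they meet. Up to logarithms, this replaces $\lambda$ by $\lambda/u$ and multiplies the volume by at most $1/u$. This is acceptable in Proposition \ref{quantProp} because $22/7\geq1$, and in Theorem \ref{volThm} because $u\gtrsim\delta^\eta$.

For Proposition \ref{quantProp} we also apply the two-ends reduction of \cite[\S2.2]{GZ}. It restricts each shading to a ball of a common radius $r$, keeping a fraction $\delta^{\eps_0}$ of it. After dilation by $1/r$ the shadings are two-ends with exponent $\eps_0$, and $(\delta,\lambda,K)$ becomes $(\delta/r,\delta^{\eps_0}\lambda/r,r^{-3}K)$. Since
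\[
r^4\cdot r^3(\lambda/r)^{d}(\delta/r)^{4-d}(\delta/r)^3=\lambda^d\delta^{4-d}\delta^3,
\]
it suffices to treat two-ends shadings, for each fixed $\eps_0>0$.

Suppose that one of the two statements fails for some $\eps$. Then there are counterexamples with $c,\eta\to0$ and $N\to\infty$, and necessarily $\delta\to0$. In both cases, half of each shading lies at distance $\gtrapprox1$ from the ends of its tube. After pigeonholing and rotating, all tubes make a small angle with the time axis. We may also assume that they all cross one time interval of length $\gtrapprox1$, and that a fraction $\gtrapprox1$ of each shading lies over this interval. Stretch this interval to $[0,1]$. These steps change all quantities by factors $\delta^{o(1)}$.

Choose $T\in\tubes$ uniformly at random. Obtain $L$ from the axis of $T$ by adding a uniformly random element of $[0,\delta]^6$ to its coefficients. Choose $t$ uniformly from the times over which $Y(T)$ lies. Then (C2) and (C3) hold, with $\lambda=1$ in the case of Theorem \ref{volThm}, and $|E|\lessapprox|\bigcup Y(T)|$. To reach a contradiction, it remains to check (C1) with $\Gamma\sim K/(\delta^3|\tubes|)$.

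Fix an exponent $N$ and a set $S$ as in (C1). Let $Q=[-C\delta,C\delta]^3$ and
\[
f(t,y)=\delta^{-3}\big|\{y'\in y+Q\colon(t,y')\in S\}\big|,
\]
so that $\int f\lesssim|S|$. Given $T$, the vector $a+tv$ has density at most $\delta^{-3}$ for each fixed $t$. So if $\Pr(L(I)\subset S\mid T)\geq u$, then $f\geq u$ on the part of $T$ over $I$.

We claim that for $u\geq\delta^N$ there is a semi-algebraic set $S_u$ of bounded complexity with $\{f\geq u\}\subset S_u\subset\{f\gtrapprox u\}$. Granting this, $|S_u|\lessapprox|S|/u$. By \eqref{PWA}, the proportion of tubes with $\Pr(L(I)\subset S\mid T)\geq u$ is $\lessapprox\Gamma|I|^{-4}|S|/u$. Summing over dyadic $u$ gives (C1).

To prove the claim, let $w(A)$, for $A\subset\RR^3$, be the supremum of $h_1h_2h_3$ over triples with the following property. There is an interval of length $h_1$ of values $y_1$, for each of which there is an interval of length $h_2$ of values $y_2$, for each of which there is an interval of length $h_3$ of values $y_3$ with $y\in A$. Clearly $w(A)\le|A|$. A semi-algebraic subset of the line contains an interval of comparable measure. Pigeonholing the fibers twice therefore gives $|A|\lesssim w(A)\log^2(1/\delta)$ for semi-algebraic $A\subset y+Q$ with $|A|\geq\delta^{N+3}$. If we replace measure by $w$ in the definition of $f$, quantifier elimination shows that the resulting function is semi-algebraic of bounded complexity. Take $S_u$ to be a suitable superlevel set of it.
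\end{proof}

\subsection{The irreducibility reduction}

From now on we fix $\eps<1/100$ with $1/\eps$ an integer, and we put
\[
\phi=\delta^{\eps^2}.
\]
The symbol $\err$ denotes a quantity that tends to $0$ with $\eps$, uniformly over configurations.

Given $L$, let $x$ be a conditionally independent copy of $X$. Thus $X$ and $x$ are two random cubes on the same line. The configuration is \emph{reducible} if there is a function $n$ from cubes to unit vectors for which the event
\[
|n(X)\cdot\xi|\le\phi,\qquad|n(X)\wedge n(x)|\le\phi
\]
is substantial. It is \emph{irreducible} if this event is negligible, uniformly in $n$. Refinements of an irreducible configuration are irreducible.

\begin{lemma}\label{irred}
If $\Gamma|E|\lessapprox1$, there is an irreducible configuration with the same $\lambda$ and $\eps_0$ that satisfies $\Gamma'|E'|\lessapprox\Gamma|E|$.
\end{lemma}

\begin{proof}
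Suppose the configuration is reducible. Fix the best value of $x$ for each $L$, and refine to the resulting event. Each segment $L([0,1])$ now lies within $O(\phi)$ of a hyperplane $W(L)$, chosen from a $\phi$-net. Moreover $X$ determines $W$ up to $O(1)$ choices. Let $E_W$ be the union of the cubes that occur with $W$. Then $\sum_W|E_W|\lesssim|E|$, so some $W$ has $\Pr(W)\gtrsim\phi^4$ and $|E_W|\lesssim|E|\Pr(W)$.

Condition on this $W$. Since $W$ is a function of $L$, (C3) is unaffected. Write $W=\{e\cdot y=\alpha+\alpha't\}$ with $|e|=1$; the coefficients are bounded because $W$ is nearly parallel to $\xi$. Replace the coordinate $e\cdot y$ by $(e\cdot y-\alpha-\alpha't)/\phi$. We obtain a configuration with
\[
\Gamma'\approx\Gamma\phi/\Pr(W),\qquad|E'|\lesssim|E_W|/\phi .
\]
The second bound holds because the image of a $\delta$-cube is a parallelepiped containing a ball of radius $\gtrsim\delta$. Thus $\Gamma'|E'|\lessapprox\Gamma|E|$.

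Let $\Xi$ be the supremum of the density of $(a,v)$, divided by $\Gamma$. The step above multiplies the density by $\lessapprox\phi^2/\Pr(W)$, so it multiplies $\Xi$ by $\lessapprox\phi$. Initially $\Xi\le\delta^{-O(1)}$. At every stage $\Xi\gtrsim1/\Gamma\gtrapprox|E|\geq\delta^4$. Hence the procedure stops after boundedly many steps.
\end{proof}

For linear subspaces $V_i$, let $|V_1\wedge\cdots\wedge V_k|$ be the norm of the wedge product of orthonormal bases of the $V_i$.

\begin{lemma}\label{trans}
Consider an irreducible configuration. Let $(L_1,x_1)$ and $(L_2,x_2)$ be conditionally independent copies of $(L,x)$ given $X$.
\begin{itemize}
\item[(a)] $|v_1-v_2|\geq\phi^2$ outside a negligible event.
\item[(b)] Suppose that $\Pi$ assigns a two-dimensional subspace to each cube, and that $\dist(\xi,\Pi(X))\le\delta^{2\eps}$ almost surely. Then $|\Pi(x_1)\wedge\Pi(x_2)|\gtrsim\phi^8$ outside a negligible event.
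\end{itemize}
\end{lemma}

\begin{proof}
If (a) fails, there is a function $V$ such that $|v-V(X)|\le\phi^2$ is substantial. By Cauchy--Schwarz, this holds at $X$ and $x$ simultaneously with substantial probability. Taking $n(X)$ parallel to $(-V_1(X),1,0,0)$ contradicts irreducibility.

For (b), we first show that the following events are negligible.
\begin{itemize}
\item[(i)] $\Pi(X)$ and $\Pi(x)$ are within distance $\phi^2$.
\item[(ii)] The projection of $n(X)$ to $\Pi(x)$ has length at most $\phi^4$. Here $n$ is any function with values in the unit sphere, and the bound is uniform in $n$.
\end{itemize}
If (i) is substantial, let $n(X)$ be the normalized projection of a random unit vector to $\Pi(X)^\perp$. For some choice of that vector, we contradict irreducibility.

Suppose (ii) is substantial. Choose four conditionally independent cubes $X,X',x,x'$ on $L$. By two applications of Cauchy--Schwarz, with substantial probability (ii) holds for all four pairs in $\{X,X'\}\times\{x,x'\}$. By (i) we may also assume that $\Pi(x)\cup\Pi(x')$ contains three unit vectors whose wedge product has norm $\gtrsim\phi^2$. Both $n(X)$ and $n(X')$ are orthogonal to these vectors up to $\phi^4$. Thus $|n(X)\wedge n(X')|\lesssim\phi^2$, and also $|n(X)\cdot\xi|\le\phi$. This again contradicts irreducibility.

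Now let $w_i\in\Pi(x_i)$ be a unit vector orthogonal to $\xi_i$. Each $\xi_i$ is within $\delta^{2\eps}$ of both $\Pi(x_i)$ and $\Pi(X)$, so
\[
|\Pi(x_1)\wedge\Pi(x_2)|\gtrsim|v_1-v_2|\,|\Pi(X)\wedge w_1\wedge w_2|-O(\delta^{2\eps}).
\]
By (i), $\dist(w_2,\Pi(X))\gtrsim\phi^2$. Given $X$, the unit normal $n$ of $\Pi(X)+\RR w_2$ is independent of $(L_1,x_1)$. So (ii) gives $|n\cdot w_1|\gtrsim\phi^4$. Together with (a), this proves (b).
\end{proof}

\subsection{A multilinear inequality}

The next lemma is an entropy form of the multilinear Kakeya inequality \cite{BCT}. Its proof follows Guth's short proof \cite{G1}, with the scale-by-scale use of entropy familiar from \cite{HS}.

\begin{lemma}\label{multi}
Let $0<w<\eta$ and $r_j=\delta^{j\eta}$ for $0\le j\le J$. Let $Y$ be a bounded random point of $\RR^4$, and let $Y_j$ be its $r_j$-cube. Let $G,F_1,\dots,F_k$ be random variables, and let $V_i$ be a subspace determined by $(G,F_i)$. Assume the following outside a negligible event.
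\begin{itemize}
\item $|V_1\wedge\cdots\wedge V_k|\geq\delta^w$.
\item For each $i$ and each $j<J$, the point $Y$ belongs to one of at most $\delta^{-w}$ sets determined by $(G,F_i,Y_j)$. Each of these sets lies within $\delta^{-w}r_{j+1}$ of a translate of $V_i$.
\end{itemize}
Then
\[
H(Y_J\mid G)\geq\sum_{i=1}^kH(Y_J\mid G,F_i)-O(\eta+Jw).
\]
\end{lemma}

\begin{proof}
Let $\Theta$ record the subspaces $V_i$ to accuracy $\delta^\eta$, so that $H(\Theta)=O(\eta)$. Decompose $\RR^4$ as the direct sum of the recorded subspaces and the orthogonal complement of their span. Fix $j$, and let $Z_1,\dots,Z_k,Z_0$ be the corresponding components of $Y$, rounded at scale $r_{j+1}$. Let $Z_{\neq i}$ denote all of them except $Z_i$, and put $G_j=(G,\Theta,Y_j)$.

Given $G_j$, the variables $Y_{j+1}$ and $(Z_0,\dots,Z_k)$ determine each other up to $\delta^{-O(w)}$ choices. The second hypothesis gives $H(Z_{\neq i}\mid G_j,F_i)=O(w)$. Hence, up to errors $O(w)$,
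\[
H(Y_{j+1}\mid G_j)\geq\sum_{i=1}^kH(Z_i\mid Z_{\neq i},G_j)\geq\sum_{i=1}^kH(Z_i\mid Z_{\neq i},G_j,F_i)\geq\sum_{i=1}^kH(Y_{j+1}\mid G_j,F_i).
\]
Sum over $j$ using the chain rule. Removing $\Theta$ from the conditioning then costs $O(\eta)$.
\end{proof}

\section{Volume bounds at the plany scales}

In this section we choose the scale $\rho$. Given $\rho$, write $R=R_\rho$. Let $\tilde L$ be a conditionally independent copy of $L$ given $(X,R)$. Let $L'$ be a copy of $L$ that is conditionally independent of $(L,\tilde L)$ given $X$. Thus $L$ and $\tilde L$ lie in a common $\rho$-tube, while $L'$ is an arbitrary line through $X$.

\begin{prop}\label{plany}
Every irreducible configuration has a refinement and a scale $\rho=\delta^\tau$, with $\tau\in\{0,\eps,2\eps,\dots,1\}$, such that every further refinement satisfies
\begin{equation}\label{top}
H(X_\rho)\geq2H(R\mid X)+2H(t_\rho\mid L)-O(\eps).
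\end{equation}
If $\tau<1$, every further refinement also satisfies
\begin{equation}\label{tri}
|(v-\tilde v)\wedge(v-v')|\geq\delta^{3\eps}\rho\quad\text{outside a negligible event.}
\end{equation}
\end{prop}

\begin{proof}
\emph{Choice of $\tau$.} Ask whether there is a plane field $\Pi$ for which the event
\begin{equation}\label{plane}
\dist(\xi,\Pi(X))\le\delta^{2\eps}
\end{equation}
is substantial. If there is not, put $\tau=0$. Then \eqref{top} is trivial. Outside a negligible event, $\xi$ is at distance at least $\delta^{2\eps}$ from the span of $\tilde\xi$ and $\xi'$. Together with Lemma \ref{trans}(a), this gives \eqref{tri}.

Otherwise, refine so that \eqref{plane} always holds. Put $r_j=\delta^{j\eps}$. For $j=1,2,\dots,1/\eps-1$ in turn, ask whether there is a function $u_j$ for which the event
\begin{equation}\label{strip}
\dist\big((0,v-u_j(X,R_{r_j})),\Pi(X)\big)\le r_{j+1}
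\end{equation}
is substantial. If there is, refine to this event and continue. If there is not, stop and put $\tau=j\eps$. If we never stop, put $\tau=1$. Both positive and negative answers persist under refinement.

\emph{Proof of \eqref{tri} for $0<\tau<1$.} By the stopping rule, $(0,v-\tilde v)$ is at distance at least $\delta^\eps\rho$ from $\Pi(X)$, outside a negligible event. Its length is $O(\rho)$. By \eqref{plane} and Lemma \ref{trans}(a), the vector $(0,v-v')$ has length at least $\phi^2$ and makes an angle $O(\delta^{2\eps}\phi^{-2})\ll\delta^\eps$ with $\Pi(X)$. So the wedge product in \eqref{tri} has norm $\gtrsim\phi^2\delta^\eps\rho$.

\emph{Proof of \eqref{top} for $\tau>0$.} Take $(L_i,x_i)$ as in Lemma \ref{trans}. By (C3), the times of $X$ and $x_i$ differ by at least $\phi$ outside a negligible event. In that case, for each $r\geq\delta$, the pair $(x_i,X_r)$ determines $R_r(L_i)$ up to $O(\phi^{-6})$ choices.

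Fix $j<\tau/\eps$, a value of $x_i$, and a value of $R_{r_j}$. Consider two lines that occur with these values, with directions $(1,v^\flat)$ and $(1,v^\sharp)$. Take points $z^\flat,z^\sharp$ within $O(\delta)$ of them and in a common $r_j$-cube. Since both lines meet $x_i$,
\[
z^\flat-z^\sharp=s\,(1,v^\flat)+s'\,(0,v^\flat-v^\sharp)+O(\delta),\qquad|s|\lesssim r_j,\quad|s'|\lesssim1.
\]
The pair $(L_i,x_i)$ has the same law as $(L,X)$, so \eqref{plane} and \eqref{strip} hold at $x_i$. They show that $z^\flat-z^\sharp$ lies within $O(r_{j+1})$ of $\Pi(x_i)$. For $j=0$, \eqref{plane} alone suffices.

We may therefore apply Lemma \ref{multi} to the center $Y$ of $X$, with $F_i=x_i$, $V_i=\Pi(x_i)$, $\eta=\eps$ and $w=9\eps^2$. Transversality is supplied by Lemma \ref{trans}(b). We obtain
\[
H(X_\rho)\geq2H(X_\rho\mid x)-O(\eps).
\]
Finally, $H(R\mid x,X_\rho)=O(\eps^2)$, and $X$ is independent of $x$ given $L$. Hence
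\[
H(X_\rho\mid x)\geq H(R\mid x)+H(X_\rho\mid L,x)-O(\eps^2)=H(R\mid X)+H(t_\rho\mid L)-O(\eps^2).\qedhere
\]
\end{proof}

\section{Trilinear Kakeya inside a $\rho$-tube}

Write $\Gamma=\delta^{-g+o(1)}$, $\lambda=\delta^{\Lambda+o(1)}$ and $b=1-\tau$. Put
\[
h=H(X),\quad h_1=H(X_\rho),\quad M=H(R\mid X),\quad p=H(t_\rho\mid L),\quad p^*=H(t_\rho\mid R).
\]
Since $R$ is a function of $L$, we have $p\le p^*$.

\begin{prop}\label{bottom}
The configuration from Proposition \ref{plany} has a refinement in which $X_\rho$, $R$ and $(R,t_\rho)$ are uniform and, for some $l\geq0$,
\begin{align}
h-h_1&\geq l+2+b-3\Lambda-p-p^*-\err,\label{cells}\\
h&\geq4-g-M-\tfrac52l-\tfrac12b-\tfrac72\Lambda-\err.\label{wolffcell}
\end{align}
If $\lambda=1$, then in addition
\begin{equation}\label{wzcell}
h\geq4-g-M-3l-\err.
\end{equation}
\end{prop}

\subsection{Main tools}

\subsubsection{Grains}

We need a weighted version of the grains decomposition of \cite{GZ}.

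\begin{lemma}\label{grains}
Fix $C_0$, and consider a probability measure on the $\sigma$-cubes in a bounded region of $\RR^4$. There are a number $1\le D\lesssim1/\sigma$ and disjoint families $O$ of cubes, of total mass $\gtrsim1/\log(2/\sigma)$, with the following properties.
\begin{itemize}
\item Each $O$ has mass $\lesssim\sigma^{-\eps}D^{-4}$.
\item Each $O$ lies over a time interval of length $O(1/D)$, and within $O(\sigma)$ of a hypersurface of degree $O_\eps(1)$.
\item Each line passes within $C_0\sigma$ of $\lesssim\sigma^{-\eps}D$ of the families.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a large integer $k=k(\eps)$, and start from the family of all cubes. A family at stage $j$ will lie over a time interval of length $O(k^{-j})$. Spread the mass of each cube uniformly over it. By polynomial partitioning \cite{GK,G2}, there is a nonzero polynomial of degree at most $k$ such that each component of the complement of its zero set carries a fraction $O(k^{-4})$ of the family's mass. Multiply it by the linear polynomials that cut the time interval into $k$ equal parts.

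The cubes within $2C_0\sigma$ of the resulting zero set form a terminal family of stage $j$. Sort the other cubes by component to get the families of stage $j+1$. A line that passes within $C_0\sigma$ of one of these enters the corresponding component, and it enters at most $2k+1$ components.

Thus a family of stage $j$ has mass at most $(Ck^{-4})^j$, and a line passes near at most $(3k)^j$ such families. Every cube is terminal by the time $k^{-j}\lesssim\sigma$. Choose the stage whose terminal families have the most mass, and put $D=k^j$. For large $k$ we have $(3C)^j\lesssim\sigma^{-\eps}$.
\end{proof}

\subsubsection{Kakeya inside a grain}

The next lemma is a version of the estimate in \cite[\S4]{RC2} that allows weights and shadings.

\begin{lemma}\label{ingrain}
Let $\delta\le\sigma\le\ell\le1$ and $m\geq\delta^3$. Let $Z\subset\RR^4$ be a hypersurface of bounded degree. Let $\nu$ be a finite measure on lines with bounded coefficients such that
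\[
\nu\{L(I)\subset S\}\lessapprox A|I|^{-4}(|S|+\sigma^4)
\]
for intervals $I\subset[0,1]$ and semi-algebraic $S$ of any fixed complexity. Suppose that $F\subset N_{C\sigma}(Z)$ lies over a time interval of length $O(\ell)$, and that $|F\cap N_{C\sigma}(L([0,1]))|\geq m\sigma^3$ for $\nu$-almost every $L$. Then for each $\eta>0$,
\[
|F|\gtrapprox m^{7/2}\sigma^{1/2}\Vert\nu\Vert/A
\qquad\text{and}\qquad
|F|\gtrapprox\delta^\eta(m/\ell)^{C_\eta}m^4\Vert\nu\Vert/A.
\]
\end{lemma}

\begin{proof}
The exponents of $m$ exceed $1$. So after pigeonholing the density of $F$ in $\sigma$-cubes, we may assume that $F$ is a union of such cubes. Mark on each line $\gtrsim m/\sigma$ points that are $\sigma$-separated and lie within $O(\sigma)$ of $F$.

The lines passing within $O(\sigma)$ of a given cube have measure $\lessapprox A$. Hence $|F|\gtrapprox\sigma^4\Vert\nu\Vert/A$. This proves the lemma when $m\lesssim\sigma$, so assume that $m/\sigma$ is large.

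Let $\mathcal N=N_{C'\sigma}(Z)$ contain all marked points. For a unit vector $e$, let $\mathcal N_e$ be the set of $z\in\mathcal N$ whose component in $\mathcal N\cap(z+\RR e)$ has length at most $C_1\sigma$. This is a semi-algebraic set of bounded complexity. If $\pi$ is the projection along $e$, then
\begin{equation}\label{fiber}
|\mathcal N_e\cap\pi^{-1}(B)|\lesssim\sigma|B|\qquad\text{for every prism }B\subset e^\perp.
\end{equation}

Fix $z\in\mathcal N$. The directions $e$ with $z+[0,C_1\sigma/2]e\subset\mathcal N$ sweep out a cone in $\mathcal N\cap B(z,C_1\sigma)$. By Wongkew's theorem they have measure $O(1/C_1)$. Take $C_1$ large and average over the vectors $e$ that are nearly orthogonal to the time axis. We find one, transverse to all the lines, for which half of the marked points (weighted by $\nu$) lie in $\mathcal N_e$.

A line meets $\mathcal N_e$ in $O(1)$ intervals. After pigeonholing, a fraction $\gtrapprox1$ of the lines therefore have a dyadic interval $I$, of a common length $r\geq\sigma$, such that $L(I)\subset\mathcal N_e$ and $L(I)$ contains $\gtrapprox m/\sigma$ marked points. We may take $m\lessapprox r\lesssim\ell$.

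Fix $I$ and apply $\pi$. We get tubes of length $\sim r$ and thickness $\sim\sigma$ in $\RR^3$, with shadings of density $\gtrapprox m/r$. By \eqref{fiber}, those contained in a prism $B$ have measure $\lessapprox Ar^{-4}\sigma|B|$. Apply Theorem \ref{known}(a), rescaled, in each ball of radius $\sim r$. A union of $\sigma$-cubes has volume at least a constant times $\sigma$ times that of its projection. Summing over the balls and over $I$ gives
\[
|F|\gtrapprox(m/r)^{5/2}(\sigma/r)^{1/2}r^4\Vert\nu\Vert/A=m^{5/2}\sigma^{1/2}r\Vert\nu\Vert/A.
\]
This proves the first bound. In the same way, Theorem \ref{known}(b) gives $|F|\gtrapprox\delta^\eta(m/r)^{C_\eta}r^4\Vert\nu\Vert/A$, which proves the second.
\end{proof}

\subsection{Proof of Proposition \ref{bottom}}

Put $\sigma=\delta/\rho=\delta^b$. Let $(a_R,v_R)$ be the center of $R$, or $0$ if $\tau=0$. Define
\[
\Psi_R(t,y)=\big(t,\ (y-a_R-tv_R)/\rho\big).
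\]
Let $X'$ be the $\sigma$-cube containing the image under $\Psi_R$ of the center of $X$. The images of $L$, $\tilde L$ and $L'$ all pass within $O(\sigma)$ of $X'$.

For each $R$, apply Lemma \ref{grains} to the conditional law of $X'$. Refine so that $X'$ belongs to one of the families $O$, and so that $D=\delta^{-l+o(1)}$ is the same for all $R$. Refine again to make $X_\rho$, $R$, $(R,t_\rho)$ and $(R,X)$ uniform. The variable $O$ is a function of $(R,X')$, and
\begin{equation}\label{Oent}
H(O\mid R)\geq4l-\eps,\qquad H(O\mid R,L)\le l+\eps,\qquad H(O\mid R,L')\le l+\eps.
\end{equation}

\subsubsection{Proof of \eqref{cells}}

We first estimate
\begin{equation}\label{three}
I(X;L'\mid R)=I(O;L'\mid R)+I(X';L'\mid R,O)+I(X;L'\mid R,X').
\end{equation}
By \eqref{Oent}, the first term is at least $3l-2\eps$.

For the second term, suppose that $\tau<1$. The images of $L$ and $\tilde L$ have bounded direction vectors $(1,(v-v_R)/\rho)$ and $(1,(\tilde v-v_R)/\rho)$. The image of $L'$ has direction vector $(1,(v'-v_R)/\rho)$, of length $O(1/\rho)$. By \eqref{tri}, the three unit directions have wedge product of norm $\gtrsim\delta^{3\eps}$. No power of $\rho$ is lost here.

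Apply Lemma \ref{multi} to these three lines, with $G=(R,O)$, $\eta=\sqrt\eps$, $w=4\eps$ and $J=\lfloor b/\eta\rfloor$. The triples $(L,X,R)$ and $(\tilde L,X,R)$ have the same law, so
\[
H(X'\mid R,O)\geq2H(X'\mid R,O,L)+H(X'\mid R,O,L')-\err.
\]
If $\tau=1$, this inequality is trivial. By \eqref{Oent}, the second term in \eqref{three} is at least $2H(X'\mid L)-2l-\err$.

For the third term, we claim that $H(X\mid R,X',L')=O(\eps^2)$. This is clear if $\tau=0$. If $\tau>0$, the pair $(R,X')$ confines $X$ to the $O(\delta)$-neighborhood of a line of direction $(1,v_R)$. By Lemma \ref{trans}(a), $L'$ crosses that line at an angle $\gtrsim\phi^2$, and the claim follows. So the third term is at least
\[
H(X\mid R,X')-\err\geq H(X\mid L)-H(X'\mid L)-\err.
\]
By (C3), $H(X\mid L)\geq1-\Lambda$ and $H(X'\mid L)\geq b-\Lambda$. Adding the three terms gives
\begin{equation}\label{info}
I(X;L'\mid R)\geq l+1+b-2\Lambda-\err.
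\end{equation}

We now remove the conditioning on $R$. Since $R$ and $L'$ are independent given $X$, and $H(X_\rho\mid R)=p^*$,
\[
I(X;L'\mid X_\rho)=I(X,R;L'\mid X_\rho)\geq I(X;L'\mid X_\rho,R)\geq I(X;L'\mid R)-p^*.
\]
Since $(X,L')$ has the same law as $(X,L)$, we also have $H(X\mid L',X_\rho)\geq1-\Lambda-p$. Finally,
\[
h-h_1=H(X\mid X_\rho)=I(X;L'\mid X_\rho)+H(X\mid L',X_\rho).
\]
Together with \eqref{info}, this proves \eqref{cells}.

\subsubsection{Proof of \eqref{wolffcell} and \eqref{wzcell}}

Let $E_{R,O}$ be the union of the cubes $X$ that occur with $(R,O)$. Since $(R,X)$ is uniform and determines $O$,
\begin{equation}\label{upper}
\sum_{R,O}|E_{R,O}|\lessapprox\delta^{4-h-M}.
\end{equation}

Each line occurs with $\lesssim\delta^{-\eps}D$ values of $O$. So there is a dyadic number $\mu\gtrsim\delta^\eps/D$ such that the event $\Pr(O\mid L)\sim\mu$ is substantial. Let $\nu_{R,O}$ be the law of $L$ restricted to the lines in $R$ with $\Pr(O\mid L)\sim\mu$. Then $\sum_{R,O}\Vert\nu_{R,O}\Vert\gtrapprox1/\mu$. By (C3), each of these lines lies in $E_{R,O}$ for a set of times of measure $\gtrapprox\lambda\mu$.

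The map $\Psi_R$ multiplies volumes by $\rho^{-3}$. By (C1), Lemma \ref{ingrain} applies to $F=\Psi_R(E_{R,O})$ and the image of $\nu_{R,O}$, with $A=\Gamma\rho^3$, $m\approx\lambda\mu$ and $\ell\sim1/D$. Its first bound gives
\[
\sum_{R,O}|E_{R,O}|\gtrapprox\Gamma^{-1}(\lambda\mu)^{7/2}\sigma^{1/2}\mu^{-1}\gtrapprox\delta^{O(\eps)}\,\Gamma^{-1}\lambda^{7/2}D^{-5/2}\sigma^{1/2}.
\]
Comparing this with \eqref{upper} proves \eqref{wolffcell}.

If $\lambda=1$, then $m/\ell\gtrapprox\delta^\eps$. The second bound in Lemma \ref{ingrain} gives
\[
\sum_{R,O}|E_{R,O}|\gtrapprox\delta^{\eta+(C_\eta+3)\eps}\,\Gamma^{-1}D^{-3}.
\]
Since $\inf_\eta\big(\eta+(C_\eta+3)\eps\big)\to0$ as $\eps\to0$, this proves \eqref{wzcell}. \qed

\section{Proof of Proposition \ref{mainProp}}

We may assume that $\Gamma|E|\lessapprox1$. By Lemma \ref{irred}, we may also assume that the configuration is irreducible. Apply Propositions \ref{plany} and \ref{bottom}. We have $\Gamma|E|\gtrapprox\delta^{4-h-g}$, so it suffices to bound $h+g$ from below, up to an error $\err$. Inequality \eqref{top} reads
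\begin{equation}\label{Mbd}
M\le\tfrac12h_1-p+\err.
\end{equation}
It remains to find a lower bound for $h_1$.

\subsection{General shadings}

We claim that
\begin{equation}\label{coarse}
h_1\geq\tau+2p^*-g.
\end{equation}
This is trivial if $\tau=0$. Otherwise, regard each $R$ as an $O(\rho)$-tube, weighted by its probability. Shade it over the intervals $t_\rho$ with $\Pr(t_\rho\mid R)=\delta^{p^*+o(1)}$. Since $R$ and $(R,t_\rho)$ are uniform, for most $R$ these intervals carry at least half of the conditional probability. For such $R$ the shading has density $\approx\rho\delta^{-p^*}$. By (C3), it is two-ends with exponent $\eps_0$ and error $\delta^{-o(1)}$.

All these shadings lie within $O(\rho)$ of the possible values of $X_\rho$, which is uniform. So (C1) and Theorem \ref{known}(c) give
\[
\rho^4\delta^{-h_1}\gtrapprox\Gamma^{-1}\rho\,(\rho\delta^{-p^*})^2,
\]
which is \eqref{coarse}.

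In \eqref{wolffcell}, bound $M$ by \eqref{Mbd} and $l$ by \eqref{cells}. This gives
\[
\tfrac72h\geq9+2b+2h_1-\tfrac32p-\tfrac52p^*-11\Lambda-g-\err.
\]
Using $p\le p^*$, \eqref{coarse} and $b+\tau=1$, we conclude that
\[
\tfrac72h\geq11-11\Lambda-3g-\err.
\]
Since $g\geq0$, it follows that $h+g\geq\frac{22}7(1-\Lambda)-\err$. Letting $\eps\to0$ proves the first estimate.

\subsection{Dense shadings}

Let $\beta\le4$ be the least exponent such that $\Gamma|E|\gtrapprox\delta^\beta$ for all configurations with $\lambda=1$. For such a configuration we have $\Lambda=0$ and $p=p^*=\tau$.

If $\tau>0$, then $(L,t)$ is also a configuration at scale $\rho$. Since $X_\rho$ is uniform, the definition of $\beta$ gives
\[
h_1\geq(4-\beta)\tau-g.
\]
This also holds when $\tau=0$. Inequality \eqref{cells} now reads $l\le h-h_1-3b+\err$. Inserting this and \eqref{Mbd} into \eqref{wzcell}, we find that
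\[
4h\geq4+\tau+9b+\tfrac52h_1-g-\err\geq13+\big(2-\tfrac52\beta\big)\tau-\tfrac72g-\err.
\]
Therefore
\[
4(4-h-g)\le\max\big(3,\ 1+\tfrac52\beta\big)+\err.
\]
Letting $\eps\to0$ and taking the supremum over configurations gives $4\beta\le\max(3,1+\frac52\beta)$. Hence $\beta\le\max(3/4,2/3)=3/4$. This completes the proof of Proposition \ref{mainProp}, and with it the proofs of Theorems \ref{maxThm} and \ref{volThm}. \qed

\section{What remains of Conjecture \ref{conj}}\label{last}

We have not proved Conjecture \ref{conj} in $\RR^4$, and we do not expect either of our exponents to be sharp. In Theorem \ref{volThm}, the worst case is now the trilinear case $\tau=0$. At the other extreme $\tau=1$, inequalities \eqref{top} and \eqref{wzcell} give dimension $10/3$.

The Nikodym maximal estimate in $\RR^4$ is a consequence of local smoothing (see \cite{T}), and hence of the result announced by OpenAI. It implies that
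\[
\Big|\bigcup_TT\Big|\lessapprox\lambda^{-4}\Big|\bigcup_TY(T)\Big|
\]
for any family of tubes with shadings of density $\lambda$. If we grant it, Theorem \ref{volThm} extends to all densities at the cost of a factor $\lambda^4$, which gives $\Vert\sum\chi_T\Vert_{4/3}\lessapprox\delta^{-3/16}$. In the same way, Conjecture \ref{conj} for $n=4$ reduces to the volume bound $|\bigcup T|\gtrapprox\delta^3|\tubes|$.

This volume bound is unlikely to be a formal consequence of the theorem for separated directions. Over $\mathbb F_{p^2}$ the Kakeya conjecture is true \cite{Dv}. Yet the Heisenberg surface \cite{MT} is a small set containing many lines, few of which lie in any one surface of bounded degree. A proof of Conjecture \ref{conj} must therefore distinguish $\RR$ from such fields. Our argument does so only through the theorem of Wang and Zahl.

\end{document}
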